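\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Falconer-type thresholds for graphs with multiple pins]{Sharp and nearly sharp Falconer-type thresholds for finite graphs with multiple pins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
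Borges, Foster, Ou, Palsson and Romero Acosta proved that a compact set in $\R^d$ of Hausdorff dimension greater than $\frac{d+k}{2}$ determines a positive measure set of edge length vectors for every $k$-degenerate graph, and for every $k$-admissible graph with pins. Borges, Ou and Pasquariello lowered the threshold to $\frac{d^2+dk+k}{2d+1}$. For $2\le k<d$ we lower it to
\[
\max\Big\{k,\ \frac d2+\frac{d+2}{4(d-k)+6}\Big\}.
\]
No threshold below $\max\{k,\frac d2\}$ is possible. Our result is therefore sharp when $k>\frac d2$, and within $\frac12$ of sharp when $k\le\frac d2$. In the latter range the threshold $\frac d2$ would imply the pinned Falconer conjecture. We prove it for sets whose Hausdorff and packing dimensions agree.
\end{abstract}

\maketitle

\section{Introduction}

Falconer \cite{Falconer} constructed compact sets $E\subset\R^d$, of any Hausdorff dimension below $\frac d2$, whose distance set $\{|x-y|:x,y\in E\}$ has zero length. His conjecture that $\dim_H(E)>\frac d2$ forces positive length was recently settled by OpenAI \cite{OpenAI}; see also \cite{BIY}. The pinned conjecture asks for a single point $x\in E$ such that $\{|x-y|:y\in E\}$ has positive length, and it is still open. The best thresholds for it are $\frac54$ in the plane \cite{GIOW} and $\frac d2+\frac14-\frac1{8d+4}$ for $d\ge3$ \cite{DORZ}.

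We are concerned with the same question for many distances at once. A finite simple graph $G=(\mathcal V,\mathcal E)$ on vertices $v_1,\dots,v_l$ determines the set
\[
\Delta^G(E)=\big\{(|x_i-x_j|)_{(v_i,v_j)\in\mathcal E}: x_1,\dots,x_l\in E\big\}\subset\R^{|\mathcal E|}.
\]
Ou and Taylor \cite{OT} treated trees, and Iosevich, Pham, Pham and Shen \cite{IPPS} treated simplices by way of pinned stars. A result for all graphs was found by Borges, Foster, Ou, Palsson and Romero Acosta \cite{BFOPR}. Call $G$ \emph{$k$-degenerate} if its vertices can be listed so that each has at most $k$ earlier neighbors. They proved that $\Delta^G(E)$ then has positive measure once $\dim_H(E)>\frac{d+k}2$, and they allowed several vertices to be pinned. Using weighted restriction estimates for the paraboloid, Borges, Ou and Pasquariello \cite{BOP} replaced $\frac{d+k}{2}$ by $\frac{d^2+dk+k}{2d+1}$. To our knowledge this is the best general threshold so far for $k\ge2$.

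Both thresholds exceed $\frac d2$ by about $\frac k2$, whereas simple examples only rule out thresholds below $\max\{k,\frac d2\}$. We show that the examples are much closer to the truth. Put
\begin{equation}\label{eq:beta}
\beta(d,k):=\max\Big\{k,\ \frac d2+\frac{d+2}{4(d-k)+6}\Big\}.
\end{equation}

\begin{thm}\label{thm:nopin}
Let $2\le k<d$ and let $G$ be a $k$-degenerate graph with at least one edge. If $E\subset\R^d$ is compact and $\dim_H(E)>\beta(d,k)$, then $\Delta^G(E)$ has positive $|\mathcal E|$-dimensional Lebesgue measure.
\end{thm}

With $u=2k-d$, the second entry in \eqref{eq:beta} is at most $k$ exactly when $(u-1)(d+2-u)\ge0$. It follows that
\begin{equation}\label{eq:cases}
\beta(d,k)=k\quad\text{if }k>\tfrac d2,\qquad\qquad \tfrac d2<\beta(d,k)<\tfrac{d+1}2\quad\text{if }k\le\tfrac d2 .
\end{equation}
The threshold of \cite{BOP} is larger than both $k$ and $\frac{d+1}2$ when $2\le k<d$, so Theorem \ref{thm:nopin} improves it in every such case. For $k>\frac d2$ the theorem is best possible (Proposition \ref{prop:sharp}). The same threshold holds with pins, by Theorem \ref{thm:A} below.

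The ideal statement would have the threshold $\max\{k,\frac d2\}$ for all $k<d$. For $k\le\frac d2$ we do not prove this for arbitrary sets. A single edge with one pin belongs to the class of graphs in question, so in that range the statement contains the pinned Falconer conjecture. We do prove it, for all $k<d$, when the Hausdorff dimension of $E$ equals its packing dimension $\dim_P(E)$; this is Theorem \ref{thm:B}. The case $k=1$ gives the pinned conjecture for such sets in every dimension. In the plane that case is due to Liu \cite{Liu26}, and Shmerkin and Wang \cite{SW} had shown in all dimensions that such sets have pinned distance sets of Hausdorff dimension $1$. We know of no earlier proof of positive length for $d\ge3$.

As in \cite{BFOPR}, everything rests on stars, that is, on the distances from a variable point to $k$ pins. The star theorem of \cite{IPPS} applies to every Frostman measure, and Example \ref{ex:lenz} shows that a loss of about $\frac k2$ is unavoidable in that generality. We are free, however, to choose the measure, and we choose one that gives no mass to proper affine subspaces. Bright, Ortiz and Zakharov \cite{BOZ}, building on the radial projection theorems of \cite{OSW,Ren}, showed that such a measure has very little mass near the flat spanned by a typical tuple of its points. Now freeze $k-1$ of the pins. Their level sets are spheres, and on each sphere the squared distance to the last pin is an affine function. By \cite{BOZ}, the directions of these affine functions form a set as large as it could be, so freezing pins costs no dimension on the side of the pins. The estimate of Du and Zhang \cite{DZ} on each sphere then gives $\beta(d,k)$.

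Several of the ideas have close antecedents. Borges, Foster, Iosevich, Ou and Palsson \cite{BFIOP} freeze all pins but one and use \cite{BOZ} in this way to study the volume of a simplex. Weighted restriction estimates were applied to pinned distances in \cite{Liu19} and to stars in \cite{BOP}. The proof of Theorem \ref{thm:B} adapts the multiscale $L^2$ method of \cite{Liu26,GLW}, and its removal of bad directions at each scale goes back to Keleti and Shmerkin \cite{KS}. Decreasing families of retained configurations also appear in \cite{OpenAI,BIY}. The passage from stars to graphs is the Fubini argument of \cite{OT,BFOPR}, written for measures.

Section \ref{sec:setup} states the results with pins, and Section \ref{sec:examples} discusses sharpness and examples. Section \ref{sec:flats} contains the geometric input. Stars are treated in Section \ref{sec:stars} for general sets and in Section \ref{sec:regular} for sets of nearly equal Hausdorff and packing dimension. The structural theorems are deduced in Section \ref{sec:proof}.

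\section{Setup and main results}\label{sec:setup}

A \emph{pinned graph} $(G,\mathcal P)$ is a finite simple graph together with a set $\mathcal P$ of $m\ge0$ pairwise non-adjacent vertices. Following \cite{BFOPR}, it is \emph{$k$-admissible} if the vertices can be ordered as $v_1,\dots,v_l$ so that $\mathcal P=\{v_1,\dots,v_m\}$ and each vertex has at most $k$ earlier neighbors. For $m=0$ this is $k$-degeneracy. Given pins $x=(x_1,\dots,x_m)$, set
\[
\Phi_x(x_{m+1},\dots,x_l):=(|x_i-x_j|)_{(v_i,v_j)\in\mathcal E}.
\]
Let $\Delta^G_{\mathcal P,x}(E)$ be the set of values of $\Phi_x$ at points $x_{m+1},\dots,x_l\in E$ for which $x_1,\dots,x_l$ are distinct.

An \emph{$s$-Frostman measure}, $s>0$, will mean a compactly supported Borel probability measure $\mu$ with $\mu(B(x,r))\le Cr^s$ for all $x$ and $r$. A compact set $E$ carries one for each $s<\dim_H(E)$ \cite{Mattila}. We write $\mu^n$ for the $n$-fold product and $\Leb^n$ for Lebesgue measure.

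\begin{defn}
A Frostman measure $\mu$ is \emph{$k$-abundant} if, for every $k$-admissible pinned graph with at least one edge,
\[
(\Phi_x)_*\mu^{l-m}\ll\Leb^{|\mathcal E|}\qquad\text{for $\mu^m$-almost every }x .
\]
\end{defn}

Frostman measures have no atoms. So if $E$ carries a $k$-abundant measure $\mu$, then for $\mu^m$-almost every $x$ the $\sigma$-compact set $\Delta^G_{\mathcal P,x}(E)$ has full mass for $(\Phi_x)_*\mu^{l-m}$, and hence has positive Lebesgue measure.

\begin{atheorem}[Structural theorem for arbitrary compact sets]\label{thm:A}
Let $2\le k<d$ and let $E\subset\R^d$ be compact with $\dim_H(E)>\beta(d,k)$. Then $E$ carries a $k$-abundant Frostman measure $\mu$. In particular, for every $k$-admissible $(G,\mathcal P)$ with at least one edge,
\[
\Leb^{|\mathcal E|}\big(\Delta^G_{\mathcal P,x}(E)\big)>0\qquad\text{for $\mu^m$-almost every }x\in E^m .
\]
\end{atheorem}

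Theorem \ref{thm:nopin} is the case $m=0$. For $k=1$ and arbitrary sets we add nothing to \cite{BFOPR}, where the pinned distance thresholds of \cite{GIOW,DORZ} are already reached.

\begin{atheorem}[Structural theorem for regular sets]\label{thm:B}
Let $1\le k<d$. The conclusions of Theorem \ref{thm:A} hold for every compact $E\subset\R^d$ with
\[
\dim_H(E)=\dim_P(E)>\max\{k,\tfrac d2\}.
\]
More generally, for each $0<\gamma\le1$ there is $\eta>0$, depending only on $d$ and $\gamma$, such that they hold whenever $\dim_H(E)>\max\{k,\frac d2\}+\gamma$ and $\dim_P(E)<\dim_H(E)+\eta$.
\end{atheorem}

Every vertex of a cycle has two neighbors, so cycles are $2$-admissible however they are pinned.

\begin{cor}[Cycles]\label{cor:cycles}
Let $E\subset\R^d$ be compact. Suppose that $d=3$ and $\dim_H(E)>2$, or that $d\ge4$ and $\dim_H(E)>\frac d2+\frac{d+2}{4d-2}$, or that $d\ge4$ and $\dim_H(E)=\dim_P(E)>\frac d2$. Then for every cycle $C_l$, $l\ge3$, and every set $\mathcal P$ of non-adjacent vertices, there are pins $x\in E^m$ with $\Leb^l(\Delta^{C_l}_{\mathcal P,x}(E))>0$.
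\end{cor}

\section{Sharpness and some key examples}\label{sec:examples}

\subsection{Lower bounds}
The obstruction $k$ for pinned stars was noted in \cite{BFOPR}. It persists without any pins.

\begin{prop}\label{prop:sharp}
Let $1\le k<d$ and $t<\max\{k,\frac d2\}$. There are a $k$-degenerate graph $G$ and a compact set $E\subset\R^d$ with $\dim_H(E)>t$ and $\Leb^{|\mathcal E|}(\Delta^G(E))=0$.
\end{prop}

\begin{proof}
If $t<\frac d2$, take Falconer's example \cite{Falconer} and any $k$-degenerate graph with an edge. If $t<k$, let $E$ be a self-similar set whose Hausdorff and box dimensions equal some $u\in(t,k)$. Let $G$ be the complete bipartite graph $K_{k,n}$, with $n$ so large that $(n+k)u<nk$. Listing the $k$ vertices on one side first shows that $G$ is $k$-degenerate. The set $\Delta^G(E)\subset\R^{nk}$ is a Lipschitz image of $E^{n+k}$, so its dimension is less than $nk$.
\end{proof}

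If some vertex is adjacent to $k$ pins, then the corresponding $k$ lengths range over a Lipschitz image of $E$. The condition $\dim_H(E)>k$ cannot be relaxed for any such pinned graph. For instance, the threshold $2$ in Corollary \ref{cor:cycles} is sharp in $\R^3$ as soon as two pins have a common neighbor. Falconer's example does not have equal Hausdorff and packing dimensions, and we do not claim that $\frac d2$ is necessary in Theorem \ref{thm:B}.

\subsection{Comparison of thresholds}
Some sample values follow; decimals are rounded.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|cccc}
(d,k)&\text{\cite{BFOPR}}&\text{\cite{BOP}}&\text{Theorem \ref{thm:A}}&\text{lower bound}\\ \hline
(3,2)&2.5&2.43&2&2\\
(4,2)&3&2.89&2.43&2\\
(5,3)&4&3.91&3&3\\
(7,4)&5.5&5.40&4&4\\
(100,10)&55&54.78&50.28&50\\
(100,51)&75.5&75.38&51&51
\end{array}
\]
The complete graph on $k+1$ vertices with one pin is $k$-admissible. Hence $\dim_H(E)>k$ suffices for pinned $k$-simplices whenever $\frac d2<k<d$. For $k=d-1$ this was proved by Pham, Shen and Xue \cite{PSX}.

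\subsection{The measure has to be chosen}

\begin{ex}\label{ex:lenz}
Let $p=\lfloor\frac{d+k-1}2\rfloor$, so that $k\le p<d$, and let $0<s<p$. Since $s-(d-p-1)<k$, there is a self-similar set $A\subset\R^p$ of dimension less than $k$ such that $E_0=A\times S^{d-p-1}$ carries an $s$-Frostman measure. So does $E_1=[0,1]^p\times\{0\}$. The distance from a point of $E_1$ to $(a,\theta)\in E_0$ does not depend on $\theta$. Thus for any $k$ pins in $E_1$, the distance vectors to points of $E_0$ form a Lipschitz image of $A$, which is $\Leb^k$-null. The average of the two measures is $s$-Frostman but not $k$-abundant.
\end{ex}

\section{Thin flats and localization}\label{sec:flats}

A measure on $\R^d$ is \emph{irreducible} if it vanishes on every proper affine subspace. Compactly supported measures are in \emph{good position} if every tuple formed from one point of each support is affinely independent. For a tuple $Z$, we write $\aff Z$ for its affine span and $N_r(Z)$ for the open $r$-neighborhood of $\aff Z$. We use the following result of Bright, Ortiz and Zakharov \cite[Theorem 4.4 and Lemma 4.7]{BOZ}, in the form recorded in \cite[Lemma 2.3]{BFIOP}.

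\begin{thm}[\cite{BOZ}]\label{thm:BOZ}
Let $2\le q\le d$, and let $\mu_1,\dots,\mu_q$ be irreducible $s$-Frostman measures on $\R^d$ in good position. Let $0<\sigma<\min\{s,d-q+1\}$ and $0<\varepsilon<1$. There are a constant $K$ and a Borel set $\Gamma\subset\prod_i\supp\mu_i$, of product measure at least $1-\varepsilon$, such that
\begin{equation}\label{eq:thin}
\mu_i(N_r(Z))\le Kr^\sigma\qquad\text{for all }Z\in\Gamma,\ r>0\text{ and all }i.
\end{equation}
\end{thm}

For $X=(x_1,\dots,x_k)$ define the star map
\[
S_X(y):=(|x_1-y|^2,\dots,|x_k-y|^2).
\]
We say that $\mu$ has \emph{absolutely continuous $k$-stars} if $(S_X)_*\mu\ll\Leb^k$ for $\mu^k$-almost every $X$. Squaring the distances has no effect on this property.

Let $k<d$ and let $\mu$ be an irreducible $s$-Frostman measure. A \emph{block} is a product $B_0\times\dots\times B_k$ of open balls, with rational centers and radii and positive $\mu$-measure, such that every tuple in $\overline{2B_0}\times\dots\times\overline{2B_k}$ is affinely independent. Given a block, let $\mu_i$ be the normalized restriction of $\mu$ to $B_i$. These measures are irreducible, $s$-Frostman and in good position. Put
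\[
\bmu:=\mu_1\times\dots\times\mu_k,\qquad \Omega:=\supp\mu_0\times\dots\times\supp\mu_k .
\]
Points of $\Omega$ are written $Z=(x_0,X)$, and $\Gamma_X=\{y:(y,X)\in\Gamma\}$ denotes a section.

\begin{lem}\label{lem:local}
Suppose that for every block and every $0<\varepsilon<1$ there is a Borel set $\Gamma\subset\Omega$ with $(\mu_0\times\bmu)(\Gamma)\ge1-\varepsilon$ such that $(S_X)_*(\mu_0|_{\Gamma_X})\ll\Leb^k$ for $\bmu$-almost every $X$. Then $\mu$ has absolutely continuous $k$-stars.
\end{lem}

\begin{proof}
By irreducibility, $\mu^{k+1}$-almost every tuple is affinely independent, and so lies in a block. Take $\varepsilon=\frac12,\frac13,\dots$ in each block, and intersect each resulting set $\Gamma$ with its block. We get countably many sets that cover $\mu^{k+1}$-almost everything. For $\mu^k$-almost every $X$, their sections cover $\mu$-almost every $y$, and the restriction of $\mu$ to each section has an absolutely continuous image under $S_X$.
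\end{proof}

In the next two sections we work in a fixed block. Implicit constants may depend on $\mu$, the block, $K$ and the exponents, but not on points or scales. By compactness, all simplices with vertices in distinct balls $2B_i$ have volumes and heights comparable to $1$. The Fourier transform is $\widehat\omega(\xi)=\int e^{-2\pi i\xi\cdot y}\,d\omega(y)$.

\section{Pinned stars in arbitrary sets}\label{sec:stars}

\begin{thm}\label{thm:stars}
Let $2\le k<d$. An irreducible $s$-Frostman measure on $\R^d$ with $s>\beta(d,k)$ has absolutely continuous $k$-stars.
\end{thm}

We need the weighted restriction estimate of Du and Zhang \cite[Theorem 2.3]{DZ} in its version for the sphere, which is the dual form of their spherical decay estimate \cite[Theorem 2.8]{DZ}. Here $d\theta$ is surface measure.

\begin{thm}[\cite{DZ}]\label{thm:DZ}
Let $D\ge3$, $\frac D2<\alpha<D$ and $\epsilon>0$. Let $\lambda$ be a measure on the unit ball of $\R^D$ with $\lambda(B(x,r))\le r^\alpha$ for all $x$ and $r$. Then for $R\ge1$ and $g\in L^2(S^{D-1})$,
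\[
\int|\widehat{g\,d\theta}(Rx)|^2\,d\lambda(x)\le C(D,\alpha,\epsilon)\,R^{-\alpha+\alpha/D+\epsilon}\|g\|_2^2 .
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:stars}]
Put $D=d-k+2$, so that $3\le D\le d$, and let
\[
e(\sigma):=d-s-\sigma+\frac{\sigma+1}{D}.
\]
We have $e(D-1)=k-s<0$. Also $e(s)<0$, because this inequality is equivalent to $s>\frac d2+\frac{d+2}{4D-2}$. Hence we can fix $\sigma$ with $\frac D2-1<\sigma<\min\{s,D-1\}$ and $e(\sigma)<0$.

Fix a block, and let $\Gamma$ be given by Theorem \ref{thm:BOZ} for the $k$ measures $\mu_1,\dots,\mu_k$. We claim that for $R\ge1$ and $\epsilon>0$,
\begin{equation}\label{eq:shell}
\int_\Gamma\int_{R\le|\xi|\le2R}\big|\widehat{(S_X)_*\mu_0}(\xi)\big|^2\,d\xi\,d\bmu(X)\lesssim R^{e(\sigma)+\epsilon}.
\end{equation}
Summing over dyadic $R$ then gives $(S_X)_*\mu_0\in L^2(\R^k)$ for $\bmu$-almost every $X\in\Gamma$. Lemma \ref{lem:local}, applied to $\supp\mu_0\times\Gamma$, finishes the proof.

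\medskip
\textbf{Step 1: smoothing.} Choose $\kappa\in C_c^\infty(2B_0)$ equal to $1$ on $\overline{B_0}$, and a Schwartz function $\psi$ with $\widehat\psi=1$ on the unit ball. For $|\xi|\le2R$, the phase $\xi\cdot S_X$ has derivatives of size $O(R)$ on $2B_0$. By non-stationary phase, the Fourier transform of $\kappa e^{-2\pi i\xi\cdot S_X}$ is $O_M(|w|^{-M})$ at frequencies $|w|\ge C_0R$, for a suitable $C_0$ and every $M$. Put $f=\kappa\cdot\big(\mu_0*(C_0R)^d\psi(C_0R\,\cdot)\big)$. Then for every $M$,
\[
\widehat{(S_X)_*\mu_0}(\xi)=U_X(\xi)+O_M(R^{-M}),\qquad U_X(\xi):=\int e^{-2\pi i\xi\cdot S_X(y)}f(y)\,dy .
\]
The Frostman condition gives $\|f\|_2^2\le\|f\|_1\|f\|_\infty\lesssim R^{d-s}$. It remains to prove \eqref{eq:shell} for $U_X$. Some coordinate of $\xi$ has size at least $R/\sqrt k$, and \eqref{eq:thin} is symmetric in the indices. So it suffices to integrate over $\xi=(\xi',\xi_k)\in\R^{k-1}\times I$, where $I=\{R/\sqrt k\le|\xi_k|\le2R\}$.

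\medskip
\textbf{Step 2: reduction to spheres.} Freeze $X'=(x_1,\dots,x_{k-1})$. After a rigid motion, $\R^d=\R^{k-2}\times\R^D$ with $x_1=0$ and $x_i=(a_i,0)$ for $i<k$. Write $x_k=(a,b)$ and $y=(u,r\theta)$, where $r>0$ and $\theta\in S^{D-1}$. Since $|b|$ and $r$ are the distances of $x_k$ and $y$ from $\aff X'$, we have $|b|\sim1$, and $r\sim1$ on the support of $f$. Moreover
\begin{align*}
|x_i-y|^2&=t_i(u,r):=|u-a_i|^2+r^2\qquad(i<k),\\
|x_k-y|^2&=h(u,r)-2r\,b\cdot\theta,\qquad h(u,r):=|u-a|^2+r^2+|b|^2 .
\end{align*}
As $t_i-t_1=|a_i|^2-2a_i\cdot u$, the map $(u,r)\mapsto t=(t_1,\dots,t_{k-1})$ is injective. Its Jacobian has size $2^{k-1}r|\det(a_2,\dots,a_{k-1})|\sim1$, where the determinant is $1$ if $k=2$. With $f_{u,r}(\theta)=f(u,r\theta)$,
\[
U_X(\xi)=\iint e^{-2\pi i\xi'\cdot t(u,r)}\,e^{-2\pi i\xi_kh(u,r)}\,\widehat{f_{u,r}\,d\theta}(-2r\xi_kb)\,r^{D-1}\,dr\,du .
\]
Change variables to $t$, apply Plancherel's theorem in $\xi'$, and change back. This gives
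\begin{equation}\label{eq:planch}
\int_{\R^{k-1}}|U_X(\xi',\xi_k)|^2\,d\xi'\lesssim\iint\big|\widehat{f_{u,r}\,d\theta}(-2r\xi_kb)\big|^2\,dr\,du .
\end{equation}

\medskip
\textbf{Step 3: averaging over the last pin.} Fix $r\sim1$. Let $\Lambda$ be the image of the measure $d\xi_k\,d\mu_k(x_k)$ on $I\times\{x_k:(X',x_k)\in\Gamma\}$ under the map $(\xi_k,x_k)\mapsto-2r\xi_kb$. It is supported in a ball $B(0,CR)\subset\R^D$. We claim that
\begin{equation}\label{eq:Lambda}
\Lambda(B(\zeta,\varrho))\lesssim\varrho\,(\varrho/R)^\sigma\qquad\text{for all }\zeta\in\R^D,\ \varrho>0 .
\end{equation}
Suppose that one pair $(\xi_k^*,x_k^*)$ is mapped into the ball. Any other such pair satisfies $|\xi_kb-\xi_k^*b^*|\lesssim\varrho$, so $\dist(b,\R b^*)\lesssim\varrho/R$. Since $\aff(X',x_k^*)=\R^{k-2}\times\R b^*$, this says that $x_k\in N_{C\varrho/R}(X',x_k^*)$. By \eqref{eq:thin}, such points $x_k$ have $\mu_k$-measure $\lesssim(\varrho/R)^\sigma$. For each of them, $\xi_k$ lies in an interval of length $O(\varrho)$. This proves \eqref{eq:Lambda}.

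By \eqref{eq:Lambda}, the image of $cR^{-1}\Lambda$ under $\zeta\mapsto\zeta/(CR)$ satisfies the hypothesis of Theorem \ref{thm:DZ} with $\alpha=\sigma+1$, for some $c\sim1$. Therefore
\begin{equation}\label{eq:weighted}
\int|\widehat{f_{u,r}\,d\theta}|^2\,d\Lambda\lesssim R^{-\sigma+\frac{\sigma+1}D+\epsilon}\|f_{u,r}\|_{L^2(S^{D-1})}^2 .
\end{equation}
Integrate \eqref{eq:planch} in $\xi_k$ and $x_k$, apply \eqref{eq:weighted}, and use
\[
\iint\|f_{u,r}\|_2^2\,dr\,du\sim\|f\|_2^2\lesssim R^{d-s}.
\]
The result is $O(R^{e(\sigma)+\epsilon})$, uniformly in $X'$. Integrating in $X'$ gives \eqref{eq:shell}.
\end{proof}

\begin{rem}
The sharp range $k>\frac d2$ does not require Theorem \ref{thm:DZ}. The elementary bound $\int_{B_R}|\widehat{g\,d\theta}|^2\lesssim R\|g\|_2^2$, together with the case $\varrho=1$ of \eqref{eq:Lambda}, gives \eqref{eq:weighted} with the exponent $1-\sigma$. This already yields the threshold $\max\{k,\frac{d+1}2\}$.
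\end{rem}

\section{Special case: pinned stars in regular sets}\label{sec:regular}

\begin{thm}\label{thm:regular}
For $d\ge2$ and $0<\gamma\le1$ there is $\eta=\eta(d,\gamma)>0$ with the following property. Let $1\le k<d$ and $s\ge\max\{k,\frac d2\}+\gamma$. Let $\mu$ be an irreducible $s$-Frostman measure on $\R^d$ whose support meets $O(\delta^{-s-\eta})$ dyadic cubes of each side length $\delta\le1$. Then $\mu$ has absolutely continuous $k$-stars.
\end{thm}

The proof occupies the rest of this section. At each frequency we discard a small set of configurations and estimate the remainder by alternating between orthogonality and averaging along tubes.

\subsection{Notation}
Choose an integer $J\ge1$ with $d2^{-J}\le\gamma/8$, and set
\[
\eta:=\frac{\gamma}{16J},\qquad\sigma:=\min\{s,d-k\}-\frac\gamma2>0 .
\]
Then $s+\sigma-d\ge\gamma/2$. Fix a block, and let $\Gamma\subset\Omega$ be given by Theorem \ref{thm:BOZ} for the $k+1$ measures $\mu_0,\dots,\mu_k$. By Lemma \ref{lem:local}, it is enough to show that $(S_X)_*(\mu_0|_{\Gamma_X})\ll\Leb^k$ for $\bmu$-almost every $X$.

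For $x,y\in\R^d$ put $\tilde x=(x,1)$ and $\Pi(y)=(-2y,|y|^2)$, so that $|x-y|^2=|x|^2+\tilde x\cdot\Pi(y)$. For a tuple $Z$ with entries $x_i$, let $L_Z\xi=\sum_i\xi_i\tilde x_i\in\R^{d+1}$. Then $|L_Z\xi|\sim|\xi|$ for $Z\in\Omega$, and every finite measure $\omega$ satisfies
\begin{equation}\label{eq:lift}
|\widehat{(S_X)_*\omega}(\xi)|=|\widehat{\Pi_*\omega}(L_X\xi)| .
\end{equation}

\begin{lem}\label{lem:exchange}
Suppose that $Z,Z'\in\Omega$ agree except in the entry with index $p$. If $\xi'_p\ne0$, then
\[
\dist(x_p',\aff Z)\lesssim|L_Z\xi-L_{Z'}\xi'|\,/\,|\xi'_p| .
\]
\end{lem}

\begin{proof}
Solving for $\tilde x_p'$ gives $\tilde x_p'=\sum_ic_i\tilde x_i+(w,w_0)$, where $(w,w_0)=(L_{Z'}\xi'-L_Z\xi)/\xi_p'$. The last coordinate shows that $\sum_ic_i+w_0=1$. So $\sum_ic_ix_i+w_0x_0$ lies in $\aff Z$, and it differs from $x'_p$ by $w-w_0x_0$.
\end{proof}

For $n\ge0$ let $R_n=2^{2^Jn}$. We fix $n\ge1$ until Subsection \ref{sub:sum}, write $R=R_n$, and use the scales
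\[
\rho_j:=2^{2^jn},\qquad\delta_j:=\rho_j/R\qquad(0\le j\le J).
\]
Thus $\rho_{j+1}=\rho_j^2$, $\delta_{j+1}=\rho_j\delta_j$ and $\rho_J=R$. Let $\mathcal T_j$ be the family of dyadic cubes in $\R^d$ of side $1/\rho_j$. Let $\mathcal Q_j$ be the family of products $Q=Q_1\times\dots\times Q_k$ of dyadic cubes in $\R^d$ of side $\delta_j$. A \emph{$j$-cell} is a set $\tau\times Q$ with $\tau\in\mathcal T_j$ and $Q\in\mathcal Q_j$. As $j$ grows, $\tau$ shrinks and $Q$ expands.

The $(J-1)$-cells are the dyadic cubes of side $R^{-1/2}$. Let $\Gamma_n$ be the union of those that meet $\Gamma$. The sets $\Gamma_n$ decrease with $n$ and contain $\Gamma$. Moving $Z\in\Omega$ by $O(R^{-1/2})$ moves a bounded part of $\aff Z$ by $O(R^{-1/2})$, so \eqref{eq:thin} gives
\begin{equation}\label{eq:thinn}
\mu_i(N_r(Z))\lesssim r^\sigma\qquad\text{for }Z\in\Gamma_n\cap\Omega,\ r\gtrsim R^{-1/2},\ 0\le i\le k .
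\end{equation}

\subsection{Discarding heavy configurations}
Let $C_1$ be a large constant, which will be fixed in Lemma \ref{lem:tube}. Write $I_j(x)$ for the dyadic cube of side $\delta_j$ containing $x$. For $0\le j<J$, call $Z\in\Omega$ \emph{$j$-light} if
\[
\mu_i\big(I_{j+1}(x_i)\cap N_{C_1\delta_j}(Z)\big)\le R^{2\eta}\rho_j^{-\sigma}\,\mu_i(I_{j+1}(x_i))\qquad\text{for }1\le i\le k .
\]

\begin{lem}\label{lem:light}
The points of $\Gamma_n\cap\Omega$ that are not $j$-light have $(\mu_0\times\bmu)$-measure $O(R^{-\eta})$.
\end{lem}

\begin{proof}
Fix $i\geq1$, the entry $x_i$, and a point $x'\in I_{j+1}(x_i)$ with $u:=|x'-x_i|>0$. We first show that the choices of the other $k$ entries for which
\begin{equation}\label{eq:event}
Z\in\Gamma_n\cap\Omega\quad\text{and}\quad x'\in N_{C_1\delta_j}(Z)
\end{equation}
have measure $\lesssim(\delta_j/u)^\sigma$. We may assume that $u>2C_1\delta_j$. Let $z$ be the point of $\aff Z$ nearest to $x'$, and write $(z-x_i,0)=L_Z\xi$. Then $|\xi|\sim u$ and the coordinates of $\xi$ sum to zero, so $|\xi_p|\gtrsim u$ for some $p\ne i$.

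Split according to $p$, and freeze all entries except $x_p$. If $Z$ and $Z'$ both satisfy \eqref{eq:event} with this $p$, then $|L_Z\xi-L_{Z'}\xi'|\le2C_1\delta_j$. Lemma \ref{lem:exchange} gives $x_p'\in N_{C\delta_j/u}(Z)$. Since $\delta_j/u\gtrsim1/\rho_j\ge R^{-1/2}$, the bound we want follows from \eqref{eq:thinn}.

Next, $\sigma<s$ implies $\int_{I_{j+1}(x_i)}|x'-x_i|^{-\sigma}\,d\mu_i(x')\lesssim\delta_{j+1}^{s-\sigma}$. By Fubini's theorem,
\[
\int_{\Gamma_n}\frac{\mu_i\big(I_{j+1}(x_i)\cap N_{C_1\delta_j}(Z)\big)}{\mu_i(I_{j+1}(x_i))}\,d(\mu_0\times\bmu)(Z)
\lesssim\rho_j^{-\sigma}\delta_{j+1}^{s}\int\frac{d\mu_i(x_i)}{\mu_i(I_{j+1}(x_i))}.
\]
The last integral counts the cubes of side $\delta_{j+1}$ with positive mass, so it is $O(\delta_{j+1}^{-s-\eta})$. The right side is therefore $O(R^\eta\rho_j^{-\sigma})$, and Markov's inequality completes the proof.
\end{proof}

For $j<J$, let $\chi_j$ be the indicator function of the union of the $j$-cells that contain a $j$-light point. For $j=J-1$ we also multiply by the indicator of $\Gamma_n$. In all cases $\chi_j$ is constant on $j$-cells. Put $\chi=\chi_0\chi_1\cdots\chi_{J-1}$. Lemma \ref{lem:light} gives
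\begin{equation}\label{eq:discard}
\chi\le\mathbf 1_{\Gamma_n},\qquad\int(\mathbf 1_{\Gamma_n}-\chi)\,d(\mu_0\times\bmu)\lesssim R^{-\eta}.
\end{equation}

\subsection{A tube estimate}
Let $\mathcal A=\{\xi\in\R^k:R_{n-1}\le|\xi|\le2R\}$, and note that $|\xi|\sim R$ on $\mathcal A$. Define measures on $\R^{d+1}$ by
\[
\lambda_X:=(L_X)_*(\Leb^k|_{\mathcal A}),\qquad\lambda_Q:=\int_Q\lambda_X\,d\bmu(X).
\]
Fix an even function $\phi\sim(1+|\zeta|)^{-d-2}$ on $\R^{d+1}$ whose Fourier transform has compact support. One may take $(1+|\cdot|)^{-d-2}*|\varphi|^2$, where $\widehat\varphi\in C_c^\infty$ is even and nonzero. Put $\phi_\rho=\rho^{-d-1}\phi(\cdot/\rho)$. A standard computation gives $\phi_\rho*\phi_{\rho'}\lesssim\phi_{\rho'}$ for $\rho\le\rho'$.

Let $j<J$ and $\rho=\rho_j$. For each $\tau\in\mathcal T_j$ that meets $\supp\mu_0$, pick $y_\tau\in\tau\cap\supp\mu_0$ and define the tube
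\[
T_\tau:=\{t\tilde y_\tau+w:\ |t|\le\rho^2,\ w\in\R^{d+1},\ |w|\le\rho\},\qquad|T_\tau|\sim\rho^{d+2}.
\]
For $Q'\in\mathcal Q_{j+1}$, let $\Lambda_{\tau,Q'}$ be the sum of $\lambda_Q$ over those $Q\in\mathcal Q_j$ with $Q\subset Q'$ and $\chi_j=1$ on $\tau\times Q$.

\begin{lem}\label{lem:tube}
If $C_1$ is large enough, then for every $v\in\R^{d+1}$,
\[
|T_\tau|^{-1}\Lambda_{\tau,Q'}(v+T_\tau)\lesssim R^{2\eta}\rho^{d-k-\sigma}\,(\lambda_{Q'}*\phi_{\rho^2})(v).
\]
\end{lem}

\begin{proof}
For $1\le i\le k$, let $Y_i$ be the set of $X\in Q'\cap\supp\bmu$ such that $\chi_j(y_\tau,X)=1$ and
\[
L_X\xi\in v+T_\tau\quad\text{for some }\xi\in\mathcal A\text{ with }|\xi_i|\ge|\xi|/\sqrt k .
\]
Only the points $X\in\bigcup_iY_i$ contribute to $\Lambda_{\tau,Q'}(v+T_\tau)$. Each of them has $\lambda_X(v+T_\tau)\lesssim\rho^k$. Indeed, if $L_X\xi$ and $L_X\xi'$ both lie in $v+T_\tau$, then $|L_{(y_\tau,X)}(t,\xi-\xi')|\le2\rho$ for some $t$, and so $|\xi-\xi'|\lesssim\rho$.

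To bound $\bmu(Y_i)$, freeze all pins except the $i$th. Suppose that the resulting section of $Y_i$ is nonempty, fix $X$ in it, and put $Z=(y_\tau,X)$. For any $X'$ in the same section there are $t,\xi,\xi'$ with $|\xi_i'|\gtrsim R$ and
\[
|L_{(y_\tau,X')}(0,\xi')-L_Z(t,\xi)|\le2\rho .
\]
By Lemma \ref{lem:exchange}, some $z\in\aff Z$ has $|z-x_i'|\lesssim\rho/R=\delta_j$. Both $x_i$ and $x_i'$ lie in $Q_i'$, so $|z-x_i|\lesssim\delta_{j+1}$. With $x_0=y_\tau$, it follows that
\[
z=x_i+\sum_{p\ne i}c_p(x_p-x_i),\qquad|c_p|\lesssim\delta_{j+1}.
\]
The $j$-cell of $Z$ contains a $j$-light point $Z^*$, which we choose independently of $X'$. Replacing $Z$ by $Z^*$ in the last formula moves $z$ by $O(\delta_j+\delta_{j+1}/\rho)=O(\delta_j)$. None of these constants depends on $C_1$. So for large $C_1$ we have $x_i'\in Q_i'\cap N_{C_1\delta_j}(Z^*)$. Since $Z^*$ is $j$-light, the section has $\mu_i$-measure at most $R^{2\eta}\rho^{-\sigma}\mu_i(Q_i')$. Therefore
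\begin{equation}\label{eq:upper}
\Lambda_{\tau,Q'}(v+T_\tau)\lesssim R^{2\eta}\rho^{k-\sigma}\bmu(Q').
\end{equation}

If the left side of \eqref{eq:upper} is nonzero, then $|L_X\xi-v|\lesssim\rho^2$ for some $X\in Q'$ and $\xi\in\mathcal A$. As $R\delta_{j+1}=\rho^2$, we get $|L_{X'}\xi'-v|\lesssim\rho^2$ for all $X'\in Q'$ and all $\xi'\in\mathcal A\cap B(\xi,\rho^2)$. The last set has measure $\gtrsim\rho^{2k}$, because $\rho^2\le R$. Hence
\[
(\lambda_{Q'}*\phi_{\rho^2})(v)\gtrsim\rho^{2k-2d-2}\bmu(Q').
\]
Comparing this with \eqref{eq:upper} proves the lemma.
\end{proof}

\subsection{Iteration over scales}

\begin{prop}\label{prop:iterate}
Let $\nu'_{n,X}:=(S_X)_*\big(\chi(\cdot,X)\mu_0\big)$. Then
\[
\int\!\!\int_{\mathcal A}|\widehat{\nu'_{n,X}}(\xi)|^2\,d\xi\,d\bmu(X)\lesssim R^{-\gamma/4}.
\]
\end{prop}

\begin{proof}
For $Q\in\mathcal Q_j$, the function $(\chi_j\cdots\chi_{J-1})(\cdot,X)$ is the same for all $X\in Q$; for $j=J$ it is taken to be $1$. Let $\omega_{j,Q}$ be $\mu_0$ multiplied by this function. For any cube $\tau$, let $F_{j,Q,\tau}$ be the Fourier transform of $\Pi_*(\omega_{j,Q}|_\tau)$. Define
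\[
A_j:=\sum_{Q\in\mathcal Q_j}\sum_{\tau\in\mathcal T_j}\int|F_{j,Q,\tau}|^2\,(\lambda_Q*\phi_{\rho_j})\,d\zeta .
\]

\textbf{The first and last scales.} For $\tau\in\mathcal T_0$, the function $|F_{0,Q,\tau}|^2$ has Fourier support in $B(0,C/\rho_0)$, so $|F_{0,Q,\tau}|^2\lesssim|F_{0,Q,\tau}|^2*\phi_{\rho_0}$. By \eqref{eq:lift} and the Cauchy--Schwarz inequality over the $O(\rho_0^d)$ relevant cubes $\tau$, the integral in the proposition is $\lesssim\rho_0^dA_0$. At the other end, $|F_{J,Q,\tau}|\le\mu_0(\tau)$, and the measures $\lambda_Q$ have total mass $O(R^k)$. Hence
\[
A_J\lesssim R^k\sum_{\tau\in\mathcal T_J}\mu_0(\tau)^2\lesssim R^{k-s}.
\]

\textbf{From one scale to the next.} Let $j<J$ and $\rho=\rho_j$. If $Q\subset Q'\in\mathcal Q_{j+1}$ and $\tau\in\mathcal T_j$, then $F_{j,Q,\tau}$ is $F_{j+1,Q',\tau}$ times the value of $\chi_j$ on $\tau\times Q$. Thus
\[
A_j=\sum_{Q'\in\mathcal Q_{j+1}}\sum_{\tau\in\mathcal T_j}\int|F_{j+1,Q',\tau}|^2\,(\Lambda_{\tau,Q'}*\phi_\rho)\,d\zeta .
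\]
Fix $Q'$ and $\tau$, and abbreviate $F=F_{j+1,Q',\tau}$, $T=T_\tau$ and $\Lambda=\Lambda_{\tau,Q'}$. For $y\in\tau$,
\[
|\Pi(y)-\Pi(y_\tau)|\lesssim\rho^{-1},\qquad\tilde y_\tau\cdot(\Pi(y)-\Pi(y_\tau))=|y-y_\tau|^2\lesssim\rho^{-2}.
\]
So $|F|^2$ has Fourier support in a fixed multiple of the box dual to $T$. It follows that $|F|^2\lesssim|F|^2*w_T$, where $w_T(\zeta)=|T|^{-1}(1+\|\zeta\|_T)^{-3(d+2)}$ and $\|\cdot\|_T$ is the norm with unit ball $T$. We have $w_T\lesssim w_T*|T|^{-1}\mathbf 1_T$. Since $T\subset B(0,C\rho^2)$, we also have $\phi_{\rho^2}*w_T\lesssim\phi_{\rho^2}$. With $W=\lambda_{Q'}*\phi_{\rho^2}$, Lemma \ref{lem:tube} now gives
\[
\Lambda*\phi_\rho*w_T\lesssim R^{2\eta}\rho^{d-k-\sigma}\,W*\phi_\rho*w_T\lesssim R^{2\eta}\rho^{d-k-\sigma}\,W .
\]
Consequently
\[
\int|F|^2\,(\Lambda*\phi_\rho)\,d\zeta\lesssim R^{2\eta}\rho^{d-k-\sigma}\int|F|^2\,W\,d\zeta .
\]
Split $F$ into the functions $F_{j+1,Q',\tau'}$, where $\tau'\in\mathcal T_{j+1}$ and $\tau'\subset\tau$. The Fourier transform of $W$ is supported in $B(0,C\rho^{-2})$, and $|\Pi(y)-\Pi(y')|\ge|y-y'|$. So each of these functions is orthogonal in $L^2(W\,d\zeta)$ to all but $O(1)$ of the others. Summing over $\tau$ and $Q'$, we obtain
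\[
A_j\lesssim R^{2\eta}\rho_j^{d-k-\sigma}A_{j+1}.
\]

Finally, $d-k-\sigma>0$ and $\rho_0\rho_1\cdots\rho_{J-1}\le R$. Therefore
\[
\rho_0^dA_0\lesssim R^{d2^{-J}+2J\eta}\,R^{d-k-\sigma}\,R^{k-s}\le R^{\gamma/8+\gamma/8-\gamma/2}=R^{-\gamma/4}.\qedhere
\]
\end{proof}

\subsection{Summing over frequencies}\label{sub:sum}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
Let $\psi$ be a Schwartz function on $\R^k$ such that $\widehat\psi=1$ on $B(0,1)$ and $\widehat\psi=0$ outside $B(0,2)$. Put $\psi_n=R_n^k\psi(R_n\,\cdot)$. Suppressing $X$, write $\nu_n=(S_X)_*(\mu_0|_{(\Gamma_n)_X})$ and $\nu_n'=\nu'_{n,X}$. The measures $\nu_n$ decrease, so they converge in total variation to a measure $\nu_\infty\ge(S_X)_*(\mu_0|_{\Gamma_X})$. Hence $\nu_n*\psi_n\to\nu_\infty$ as distributions. For $n\ge2$,
\begin{align*}
\nu_n*\psi_n-\nu_{n-1}*\psi_{n-1}={}&(\nu_n-\nu_{n-1})*\psi_{n-1}+(\nu_n-\nu_n')*(\psi_n-\psi_{n-1})\\
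&+\nu_n'*(\psi_n-\psi_{n-1}).
\end{align*}
The first terms are summable in $L^1$, because $\sum_n\|\nu_{n-1}-\nu_n\|\le1$. The $L^1$ norm of the second term has $\bmu$-integral $O(R_n^{-\eta})$, by \eqref{eq:discard}. The third term has Fourier support in $\mathcal A$, so its $L^2$ norm has $\bmu$-integral $O(R_n^{-\gamma/8})$, by Proposition \ref{prop:iterate}. Thus $\nu_n*\psi_n$ converges in $L^1+L^2$ for $\bmu$-almost every $X$. For such $X$ the measure $\nu_\infty$ is absolutely continuous, and so is $(S_X)_*(\mu_0|_{\Gamma_X})$.
\end{proof}

\section{Proof of the structural Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proof}

\begin{lem}\label{lem:fubini}
A Frostman measure $\mu$ with absolutely continuous $k$-stars is $k$-abundant.
\end{lem}

\begin{proof}
Dropping coordinates shows that $\mu$ has absolutely continuous $j$-stars for $1\le j\le k$. We argue by induction on the number of unpinned vertices. For a graph without edges, which includes the case $l=m$, the claim is regarded as trivially true.

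Fix a $k$-admissible ordering, and obtain $G'$ from $G$ by deleting $v_l$. Let $j\le k$ be the degree of $v_l$. If $j=0$ there is nothing to prove, so assume $j\ge1$. With $y=(x_{m+1},\dots,x_{l-1})$, write
\[
\Phi_x(y,x_l)=\big(\Phi_x'(y),\Psi_{x,y}(x_l)\big).
\]
Here $\Phi'_x$ is the edge length map of $G'$, and $\Psi_{x,y}$ lists the distances from $x_l$ to its $j$ neighbors. Under $\mu^{l-1}$ these neighbors have distribution $\mu^j$. By the induction hypothesis and Fubini's theorem, $\mu^m$-almost every $x$ has the following two properties:
\begin{enumerate}
\item $(\Phi_x')_*\mu^{l-m-1}\ll\Leb^{|\mathcal E|-j}$;
\item $(\Psi_{x,y})_*\mu\ll\Leb^j$ for $\mu^{l-m-1}$-almost every $y$.
\end{enumerate}
Fix such an $x$ and a Borel null set $\mathcal N\subset\R^{|\mathcal E|-j}\times\R^j$. Almost every section $\mathcal N_t\subset\R^j$ is null. By (1), the section $\mathcal N_{\Phi'_x(y)}$ is null for almost every $y$. By (2), it follows that $\mu\{x_l:\Phi_x(y,x_l)\in\mathcal N\}=0$ for almost every $y$. Integrating in $y$ gives $(\Phi_x)_*\mu^{l-m}(\mathcal N)=0$.
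\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose $s$ with $\beta(d,k)<s<\dim_H(E)$, and an $s$-Frostman measure on $E$. Let $V$ be an affine subspace of least dimension $d'$ among those of positive mass, and let $\mu$ be the normalized restriction of the measure to $V$. Identifying $V$ isometrically with $\R^{d'}$ makes $\mu$ an irreducible $s$-Frostman measure, and $d'\ge s>k$. If $d'<d$, then \eqref{eq:cases} gives
\[
\beta(d',k)\le\max\{k,\tfrac{d'+1}2\}\le\max\{k,\tfrac d2\}<s .
\]
So $s>\beta(d',k)$ in every case. Apply Theorem \ref{thm:stars} in $V$, and then Lemma \ref{lem:fubini}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The first statement follows from the second. Let $\eta$ be the least of the numbers $\eta(d',\gamma)$, $2\le d'\le d$, from Theorem \ref{thm:regular}. Choose $s<\dim_H(E)$ with $s>\max\{k,\frac d2\}+\gamma$ and $\dim_P(E)<s+\eta$. By the characterization of packing dimension through box dimension \cite{Mattila}, $E$ is a countable union of compact sets of upper box dimension less than $s+\eta$.

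Restrict an $s$-Frostman measure on $E$ to one of these sets that has positive mass. Then restrict it to an affine subspace $V$ of least dimension $d'$ with positive mass, and normalize. As before $k<d'\le d$, and the resulting measure satisfies the hypotheses of Theorem \ref{thm:regular} in $V\cong\R^{d'}$. Lemma \ref{lem:fubini} completes the proof.
\end{proof}

\end{document}
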